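\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\sG}{\mathsf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\be}{\mathbf e}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\SL}{\mathrm{SL}}
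\newcommand{\Mat}{\mathrm M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\title[Integral points]{Integral points on subvarieties of special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Hardy--Littlewood asymptotic formula for integral points on
complete intersections of large rank in $\SL_n$, and in its inner forms split
over $\R$, when $n$ is large in terms of the degrees. The proof combines the
decay of matrix coefficients with a factorization of lattice points which
brings the minor arcs within reach of Weyl differencing.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $D$ be a central simple algebra of degree $n\ge 3$ over $\Q$, split over
$\R$, and $\sG=\SL_1(D)$ its group of elements of reduced norm one. Fix an
isomorphism $D\otimes\R=\Mat_n(\R)$, an order $\cO\subset D$ and a congruence
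subgroup
$$
\Ga=\sG(\Q)\cap\prod_p K_p,
$$
where $K_p$ is an open subgroup of the norm one group of $\cO\otimes\Z_p$,
equal to it for almost all $p$. The basic examples are $\SL_n(\Z)$ and the
cocompact lattices attached to division algebras. The number of $\ga\in\Ga$ of
norm at most $T$ grows like $T^{n^2-n}$ (see \cite{DRS}, \cite{EM}). We count
those which satisfy a system of equations
$$
f_1(\ga)=t_1,\ \dots,\ f_R(\ga)=t_R,
$$
without assuming that any group acts on the solutions.

The $f_i$ are polynomials with integer coefficients in a $\Z$-basis of $\cO$,
of degrees $d_i\ge1$ and with leading forms $F_i$. Put $d=\max d_i$ and
$\Delta=\sum d_i$. For each $k$ among the $d_i$, let
$Z_k\subset\Mat_n(\C)\times\Mat_n(\C)$ be the locus where the forms
$$
(x,y)\mapsto F_i(xy),\qquad d_i=k,
$$
have linearly dependent differentials. The {\em rank} of
$f=(f_1,\dots,f_R)$ is $\rho=\min_k\codim Z_k$. Our main result is an
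analogue of Birch's theorem \cite{Birch}, with $\sG$ in place of affine space:

\begin{theo}
\label{thm:main}
Assume that
\begin{equation}
\label{eqn:rank}
\rho\ge 70R^2(8d)^{d+1}\,n.
\end{equation}
Then there is a $\delta>0$ such that for every $w\in C_c^\infty(\Mat_n(\R))$
$$
\sum_{\substack{\ga\in\Ga\\ f(\ga)=t}}w(\ga/T)=
\frac{T^{n^2-n-\Delta}}{v}
\left(\fS(t)\,\fJ_w\Big(\frac{t_1}{T^{d_1}},\dots,\frac{t_R}{T^{d_R}}\Big)
+O(T^{-\delta})\right)
$$
as $T\to\infty$, uniformly in $t\in\Z^R$. In this formula
\begin{itemize}
\item $v$ is the covolume of $\Ga$ for the Leray measure $dx/d(\det x)$ on
$\SL_n(\R)$;
\item $\fS(t)$ is the absolutely convergent product of the densities
$$
\sigma_p(t)=\lim_{j\to\infty}p^{jR}\,
\vol\{g\in K_p\,|\,f(g)\equiv t\bmod p^j\},\qquad \vol(K_p)=1;
$$
\item $\fJ_w$ is the density, which exists and is continuous, of the image of
$w\mu$ under $F=(F_1,\dots,F_R)$, where $\mu$ is the Leray measure on
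$\{\det=0\}$.
\end{itemize}
\end{theo}

The densities are positive in the presence of nonsingular local solutions.
This gives an asymptotic formula in norm balls, an integral Hasse principle
and strong approximation (Corollaries~\ref{coro:ball} and \ref{coro:sa}).
Condition \eqref{eqn:rank} holds, for instance, for one polynomial of degree
$d\ge2$ with nonsingular leading form, as soon as $n\ge280(8d)^{d+1}$. Here is
an explicit application.

\begin{theo}
\label{thm:char}
Let $k\ge1$ and $n\ge280k^6(8k)^{k+1}$; for $k=1$ it suffices that
$n\ge2240$. Fix integers $a_1,\dots,a_k$ and $b\ne0$, and a norm on
$\Mat_n(\R)$. The number of $x\in\Mat_n(\Z)$ of norm at most $T$ with
$$
\det x=b,\qquad
\det(X-x)=X^n+a_1X^{n-1}+\dots+a_kX^{n-k}+\cdots
$$
is asymptotic to $c\,T^{n^2-n-k(k+1)/2}$, for some $c>0$.
\end{theo}

The case $k=1$ counts integral matrices of given determinant and trace.
Uniformity in $t$ also gives a prime number theorem for $f$ on $\Ga$
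(Theorem~\ref{thm:pnt}). It implies the following case of the conjecture of
Bourgain, Gamburd and Sarnak \cite{BGS} on prime values of polynomials on
groups, with no restriction on the degrees beyond \eqref{eqn:rank}.

\begin{theo}
\label{thm:primes}
Assume \eqref{eqn:rank}. Suppose that no prime divides
$f_1(\ga)\cdots f_R(\ga)$ for all $\ga\in\Ga$, and that the $F_i$ are
simultaneously positive at some real matrix of determinant zero. Then the
$\ga\in\Ga$ for which all $f_i(\ga)$ are prime are Zariski dense in $\sG$.
\end{theo}

The proof studies the exponential sums $\sum_\ga w(\ga/T)e(\al\cdot f(\ga))$.
Near rational points of small denominator, their main term comes from the
trivial representation in $L^2$ of a congruence quotient, and Oh's bound
\cite{Oh} controls the rest of the spectrum. Elsewhere we use a partition of
unity on projective space to write $\ga=xy$, with $x$ and $y$ independent and
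of size about $T^{1/2}$. Lattice points have density $T^{-n/2}$ in a box of
this size. This is a small loss in $n^2$ variables, so Cauchy's inequality can
remove the condition on the determinant. A second factorization shows that the
loss is correspondingly smaller for $\al$ of intermediate height.

Birch's theorem itself does not apply here, since the determinant has degree
$n$ and is singular in codimension four. Asymptotics of Hardy--Littlewood type
are known for many homogeneous varieties, see \cite{DRS}, \cite{EM},
\cite{BR}, and \cite{EMS}, where the entire characteristic polynomial is
prescribed. For general subvarieties of a semi-simple group, the closest
results known to us are upper bounds with a small power saving \cite{GN2}; for
determinant and trace see \cite{HOS}. For general polynomials the affine sieve
produces almost prime values \cite{BGS}, \cite{NS}. The idea of using the
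group law to create bilinear forms on the minor arcs is due to Bourgain and
Kontorovich \cite{BK1}, \cite{BK2}, who used products of two-by-two matrices
to represent almost all admissible integers. Our partition of unity is modelled
on Sullivan's shadows \cite{Sullivan}. The method needs lattice points to be
dense in the ambient algebra. It gives nothing for small $n$, nor for
orthogonal or symplectic groups.

Part One concerns the lattice alone. Section~\ref{sect:measures} fixes
measures, and Section~\ref{sect:coeff} draws two consequences from Oh's bound.
Section~\ref{sect:factor} contains the two central statements,
Propositions~\ref{prop:factor} and \ref{prop:flat}. The polynomials enter in
Part Two. We estimate bilinear sums over boxes in Section~\ref{sect:bilinear}
and sums over $\Ga$ in Section~\ref{sect:sums}. The three theorems are deduced
in Section~\ref{sect:final}.

\part{Lattice points}

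\section{Groups and measures}
\label{sect:measures}

\subsection{Basic notation}

Put
$$
G=\SL_n(\R),\qquad K=\mathrm{SO}(n),\qquad N=n^2,\qquad m=n^2-n.
$$
We write $|\xi|$ for the Euclidean norm on $\R^n$ and $\be$ for the last
standard basis vector. The singular values of a matrix $x$ are
$s_1(x)\ge\dots\ge s_n(x)$, and $\|x\|=s_1(x)$. For $g\in G$ one has
$\|g^{-1}\|=s_1(g)\cdots s_{n-1}(g)$. A fixed basis identifies $\cO$ with
$\Z^N$, and $|\cdot|_\infty$ is the maximum of the absolute values of the
coordinates. For $\theta\in\R$ let $e(\theta)=\exp(2\pi i\theta)$ and let
$\|\theta\|_\T$ be the distance to $\Z$.

Implied constants may depend on $D,\cO,\Ga,f,w$ and $\eps$, hence on $n$. They
never depend on $T$, $t$, $\al$ or the auxiliary parameters introduced below.

\subsection{Setup}

The group $\Ga$ is a lattice in $G$ and consists of units of $\cO$. By strong
approximation it is dense in $K_f=\prod_pK_p$ (see \cite{PR}, Theorem 7.12).
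For $q\ge1$,
$$
\Ga_q=\{\ga\in\Ga\,|\,\ga\equiv1\bmod q\cO\}
$$
is a normal subgroup of index at most $q^N$.

We will twice {\em separate variables}, in the following sense. Let
$\Phi(u,u')$ be a smooth function on $\R^N\times\R^N$ whose derivatives of
order at most $2N+1$ are $O(1)$ on a fixed ball. On a smaller concentric ball,
\begin{equation}
\label{eqn:separate}
\Phi(u,u')=\int c(\xi,\xi')\,e(\xi\cdot u)\,e(\xi'\cdot u')\,d\xi\,d\xi',
\qquad \int|c|\ll1,
\end{equation}
by Fourier inversion applied to a smooth truncation of $\Phi$.

\subsection{Volumes}

For $x\in\Mat_n(\R)$, let $x'$ be the matrix formed by the first $n-1$ rows,
$x_n$ the last row, and $h(x)$ the $(n-1)$-dimensional volume spanned by the
rows of $x'$. If $h(x)\ne0$, let $\nu$ be the unit normal to these rows for
which $\det x=h(x)\,x_n\cdot\nu$. Then
\begin{equation}
\label{eqn:h}
g^{-1}\be=h(g)\,\nu,\qquad h(g)=|g^{-1}\be|\qquad\text{for }g\in G.
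\end{equation}
The Leray measure $\mu_s$ on the smooth locus of $\{\det=s\}$ is given by
\begin{equation}
\label{eqn:leray}
\mu_s(\phi)=\int h^{-1}\int_{\nu^\perp}\phi(x',u+sh^{-1}\nu)\,du\,dx'.
\end{equation}
We take $dg=\mu_1$ as Haar measure on $G$ and put $\mu=\mu_0$. Scaling gives
\begin{equation}
\label{eqn:scale}
\int_G\phi(g/T)\,dg=T^m\mu_{T^{-n}}(\phi).
\end{equation}

\begin{lem}
\label{lem:vol}
Let $P,L\ge1$ and $z\in G$.
\begin{enumerate}
\item For $\phi$ supported in a fixed ball,
$|\mu_s(\phi)-\mu(\phi)|\ll|s|^{1/2}\|\phi\|_{C^1}$.
\item The set
$B(P,L)=\{g\in G\,|\,\|g\|\le P,\ h(g)\le P^{n-1}/L^2\}$
has volume $\ll P^m/L$, and contains $\ll P^m/L$ points of $z\Ga$.
\item The ball $\{g\in G\,|\,\|g\|\le P\}$ has volume $\ll P^m$, and contains
$\ll P^m$ points of $z\Ga$ and of $\Ga z$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $h$ is the product of the distances from each row of $x'$ to the
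span of the preceding rows. These spans have codimension at least two, so
$h^{-3/2}$ is locally integrable in $x'$. The inner integrals in
\eqref{eqn:leray} for $s$ and for $0$ differ by
$\ll\|\phi\|_{C^1}\min(1,|s|/h)\le\|\phi\|_{C^1}(|s|/h)^{1/2}$. This gives (1).

Since $h^{-1}\le L^{-1}h^{-3/2}$ when $h\le L^{-2}$, the volume bound in (2)
follows from \eqref{eqn:leray} and \eqref{eqn:scale}. Let $\Omega$ be a
neighborhood of $1$ on which $\|g^{\pm1}\|\le2$ and whose translates
$\ga\Omega$ are disjoint. By \eqref{eqn:h},
$B(P,L)\Omega\subset B(2P,L)$, which bounds the number of points of $z\Ga$.
The ball in (3) is $B(P,1)$; for $\Ga z$ use translates $\Omega\ga z$, with
$\Omega$ symmetric.
\end{proof}

\section{Matrix coefficients}
\label{sect:coeff}

\subsection{Oh's bound}

Put
$$
\Xi(g)=\prod_{i\le n/2}\big(s_i(g)/s_{n+1-i}(g)\big)^{-2/5}\le\|g\|^{-2/5}.
$$
We use the following case of Theorem 1.1 of \cite{Oh}, for the strongly
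orthogonal system of roots $\{e_i-e_{n+1-i}\}_{i\le n/2}$. Any exponent below
$1/2$ could replace $2/5$.

\begin{thm}
\label{thm:oh}
Let $\pi$ be a unitary representation of $G$ with no nonzero invariant vector.
For $K$-finite vectors $u,u'$ and $g\in G$,
$$
|\langle\pi(g)u,u'\rangle|\ll_n
(\dim\langle Ku\rangle\dim\langle Ku'\rangle)^{1/2}\,\Xi(g)\,\|u\|\,\|u'\|.
$$
\end{thm}

Expanding in $K$-types, one gets for smooth vectors
\begin{equation}
\label{eqn:smooth}
|\langle\pi(g)u,u'\rangle|\ll_n\Xi(g)\,\mathcal S(u)\,\mathcal S(u'),
\end{equation}
where $\mathcal S$ is a Sobolev norm along $K$ whose order depends only on $n$.

\subsection{Equidistribution}

The next statement is standard (compare \cite{EM}, \cite{NS}, \cite{GN1}).

\begin{prop}
\label{prop:equi}
There is a $\delta_0\in(0,1)$ such that for $\phi\in C^1(\Mat_n(\R))$
supported in a fixed ball, all $q\ge1$, all $\ga_0\in\Ga$ and large $T$,
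$$
\sum_{\ga\in\ga_0\Ga_q}\phi(\ga/T)=\frac{T^m\mu(\phi)}{v\,[\Ga:\Ga_q]}
+O\big(T^{m-\delta_0}\|\phi\|_{C^1}\big).
$$
\end{prop}

\begin{proof}
We may assume that $\|\phi\|_{C^1}=1$. Let $\chi\ge0$ be a smooth bump function
on $G$ of integral one, supported within a small distance $\eta$ of the
identity. By Lemma~\ref{lem:vol}(3) the sum is, up to $O(\eta T^m)$,
$$
\sum_{\ga\in\ga_0\Ga_q}\iint\chi(g_1)\chi(g_2)\,
\phi(g_1^{-1}\ga g_2/T)\,dg_1\,dg_2
=\int_G\phi(g/T)\,\langle\pi(g)u',u\rangle\,dg.
$$
Here $\pi$ is the regular representation on $L^2(\Ga_q\backslash G)$, and
$$
u(g)=\sum_{\ga\in\Ga_q}\chi(\ga^{-1}g),\qquad
u'(g)=\sum_{\ga\in\ga_0\Ga_q}\chi(\ga^{-1}g).
$$
Both have integral one and Sobolev norm $\ll\eta^{-B}$, where $B=B(n)$,
uniformly in $q$ and $\ga_0$. By \eqref{eqn:smooth},
$$
\langle\pi(g)u',u\rangle=\frac1{v\,[\Ga:\Ga_q]}+O(\eta^{-2B}\|g\|^{-2/5}).
$$
The error term contributes $\ll\eta^{-2B}T^{m-2/5}$. Evaluate the main term
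by \eqref{eqn:scale} and Lemma~\ref{lem:vol}(1), and take $\eta$ to be a small
negative power of $T$.
\end{proof}

\subsection{The cusps}

Put $\langle z\rangle=\max(\|z\|,\|z^{-1}\|)$. Choose a Borel set $\cF$ of
representatives for $G/\Ga$ such that each $z\in\cF$ minimizes
$\langle\cdot\rangle$ on $z\Ga$, and let
$$
\cF(H)=\{z\in\cF\,|\,\langle z\rangle\le H\}.
$$
It will matter that the following exponent is proportional to $n$.

\begin{lem}
\label{lem:cusp}
For $H\ge1$ one has $\vol(\cF\setminus\cF(H))\ll H^{-n/2}$.
\end{lem}

\begin{proof}
We may assume that $H\ge2$. Let $E$ and $\Omega$ be the images in $G/\Ga$ of
$\cF\setminus\cF(H)$ and of $\{\langle z\rangle\le2\}$. Both are
$K$-invariant. Let $a\in G$ be diagonal, with $\lfloor n/2\rfloor$ entries
$H/2$, as many entries $2/H$, and an entry $1$ if $n$ is odd. Then $a\Omega$
and $E$ are disjoint. Theorem~\ref{thm:oh}, applied to the projections of the
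two characteristic functions orthogonal to the constants, gives
$$
\vol(\Omega)\vol(E)/v\ll\Xi(a)\vol(E)^{1/2}.
$$
Thus $\vol(E)\ll H^{-\frac85\lfloor n/2\rfloor}\le H^{-n/2}$.
\end{proof}

\section{Factorization}
\label{sect:factor}

\subsection{Shadows}

For $S\ge1$ let
$$
\cA_S=\{g\in G\,|\,\|g\|\le3S,\ h(g)\ge S^{n-1}\}.
$$
This set is compact and right $K$-invariant. Let $\psi$ be the characteristic
function of the cone
$\{(\xi',\xi_n)\in\R^{n-1}\times\R\,:\,|\xi'|\le3^{-n}|\xi_n|\}$.

\begin{lem}
\label{lem:shadow}
\begin{enumerate}
\item The integral $c_S=\int_{\cA_S}\psi(g\theta)\,dg$ does not depend on
$\theta\in\R^n\setminus\{0\}$, and $c_S\gg1$.
\item If $g\in\cA_S$, $g_0\in G$ and $\psi(gg_0^{-1}\be)=1$, then
$$
\|g_0g^{-1}\|\ll\frac{\|g_0\|}{S}+\frac{S^{n-1}}{h(g_0)}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $g\in\cA_S$, with unit normal $\nu$. The singular values of $g'$ on
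$\nu^\perp$ are at most $3S$ and have product at least $S^{n-1}$. Hence they
are at least $3^{2-n}S$. For a unit vector $\theta=c\nu+\theta_1$, with
$\theta_1\perp\nu$, we have
$$
g\theta=\big(g'\theta_1,\ g_n\cdot\theta_1+c/h(g)\big).
$$
If $\psi(g\theta)=1$ then $9S|\theta_1|\le3S|\theta_1|+S^{1-n}$, so that
\begin{equation}
\label{eqn:cap}
|\theta_1|\le S^{-n}/6.
\end{equation}
Conversely, since $h(g)\le(3S)^{n-1}$, we have $\psi(g\theta)=1$ whenever
$|\theta_1|$ is a sufficiently small multiple of $S^{-n}$. These $\theta$ have
spherical measure $\gg S^{-m}$.

Right $K$-invariance shows that $c_S$ is independent of $\theta$. Averaging
over the sphere, $c_S\gg S^{-m}\vol(\cA_S)$. In \eqref{eqn:leray}, with
$s=S^{-n}$, restrict $x'$ to a small neighborhood of
$\frac{11}{10}(1_{n-1}\ 0)$ and $u$ to $|u|\le1/2$. By \eqref{eqn:scale} this
gives $\vol(\cA_S)\gg S^m$, and proves (1).

For (2), take $\theta=g_0^{-1}\be/h(g_0)$. Let $\xi$ be a unit vector and write
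$g^{-1}\xi=b\nu+\zeta$, with $\zeta\perp\nu$. Then $|b|\le(3S)^{n-1}$, and
$|\zeta|\ll1/S$ because $g'\zeta=\xi'$. By \eqref{eqn:cap},
$$
g^{-1}\xi=(b/c)\,\theta+O(1/S),\qquad |c|\ge1/2.
$$
Apply $g_0$ and use $|g_0\theta|=1/h(g_0)$.
\end{proof}

\subsection{A partition of unity}

\begin{prop}
\label{prop:factor}
Let $P,S,L\ge1$ satisfy $S^nL^2\le P^n$, and put $H=L^{2/n}$. For each
$z_0\in G$ there are finite sets $X_z,Y_z\subset\Ga$, indexed by $z\in\cF$,
with the following properties.
\begin{enumerate}
\item If $x\in X_z$ then $\|z_0xz^{-1}\|\ll P/S$. If $y\in Y_z$ then
$zy\in\cA_S$.
\item For all $\ga\in\Ga$, the number
$$
\omega(\ga)=\frac1{c_S}\int_{\cF(H)}
\#\{(x,y)\in X_z\times Y_z\,|\,xy=\ga\}\,dz
$$
lies in $[0,1]$.
\item The defect $\cD(z_0)=\sum_{\|z_0\ga\|\le P}(1-\omega(\ga))$ satisfies
$$
\cD(1)\ll P^m/L,\qquad\int_{\cF}\cD(z_0)\,dz_0\ll P^m/L.
$$
\end{enumerate}
\end{prop}

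\begin{proof}
With a large constant $C$, set
\begin{align*}
X_z&=\{x\in\Ga\,|\,\psi(zx^{-1}z_0^{-1}\be)=1,\ \|z_0xz^{-1}\|\le CP/S\},\\
Y_z&=\{y\in\Ga\,|\,zy\in\cA_S\}.
\end{align*}
Let $\ga\in\Ga$ and $g_0=z_0\ga$. In Lemma~\ref{lem:shadow}(1) take
$\theta=g_0^{-1}\be$, write $g=zy$ with $z\in\cF$ and $y\in\Ga$, and put
$x=\ga y^{-1}$. We obtain the identity
\begin{equation}
\label{eqn:unity}
1=\frac1{c_S}\int_{\cF}\ \sum_{xy=\ga}
\psi(zx^{-1}z_0^{-1}\be)\,\mathbf 1_{\cA_S}(zy)\,dz,
\end{equation}
which implies (2).

By Lemma~\ref{lem:vol}(2), those $\ga$ with $g_0\in B(P,L)$ contribute
$\ll P^m/L$ to the defect. For the others, $\|g_0\|\le P$ and
$h(g_0)>P^{n-1}/L^2\ge S^n/P$. Since $z_0xz^{-1}=g_0g^{-1}$,
Lemma~\ref{lem:shadow}(2) shows that every nonzero term in \eqref{eqn:unity}
then has $x\in X_z$. Therefore
$$
\cD(z_0)\ll\frac{P^m}L+\int_{\cF\setminus\cF(H)}\#X_z\cdot\#Y_z\,dz.
$$
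The domain of integration has volume $\ll1/L$, by Lemma~\ref{lem:cusp}.
Lemma~\ref{lem:vol}(3) gives $\#Y_z\ll S^m$, and $\#X_z\ll(P/S)^m$ if $z_0=1$.
For variable $z_0$, unfolding gives
$$
\int_{\cF}\#X_z\,dz_0\le\vol\{g\in G\,|\,\|gz^{-1}\|\le CP/S\}\ll(P/S)^m.
$$
Both bounds in (3) follow.
\end{proof}

\subsection{Non-concentration}

Consider a residue class modulo $q$ inside a box of side $P/J$. It has about
$(P/qJ)^N$ points. We show that, outside a small exceptional set, the
proportion of lattice points among them is at most $P^{-n}$ times a factor
whose exponents are linear in $n$.

\begin{prop}
\label{prop:flat}
Let $q$ be a positive integer and let $P,J,L\ge1$ satisfy
$(qJ)^nL^2\le P^n$. Put $H=L^{2/n}$ and, for $z\in\cF(H)$,
$$
\Sigma_z=\{y\in\Ga\,|\,\|zy\|\le P\}.
$$
There are subsets $E_z\subset\Sigma_z$, with
$\int_{\cF(H)}\#E_z\,dz\ll P^m/L$, such that any subset of
$\Sigma_z\setminus E_z$ which lies in one class modulo $q\cO$ and has diameter
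at most $P/J$ has cardinality
$$
\ll(P/qJ)^m\,(JL^{11})^n.
$$
The same holds for the sets $\Sigma'_z=\{x\in\Ga\,|\,\|xz^{-1}\|\le P\}$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:factor} with $S=qJ$ and $z_0=z$. Let $E_z$ consist
of the $y\in\Sigma_z$ with $\omega(y)=0$ or $zy\in B(P,L)$. Its average size
is bounded by Proposition~\ref{prop:factor}(3) and Lemma~\ref{lem:vol}(2).

Every $y\in\Sigma_z\setminus E_z$ is a product $y_0y_1$ in $\Ga$, where
$\|zy_0z_1^{-1}\|\ll P/S$ and $z_1y_1\in\cA_S$ for some $z_1\in\cF(H)$. Hence
$$
\|y_0\|\ll H^2P/S,\qquad\|y_1\|\ll HS,\qquad\|y_1^{-1}\|\ll HS^{n-1}.
$$
From $P^{n-1}/L^2<h(zy)\le\|y_1^{-1}\|\,\|y_0^{-1}\|\,H$ we also get
\begin{equation}
\label{eqn:minors}
s_1(y_0)\cdots s_{n-1}(y_0)=\|y_0^{-1}\|\gg(P/S)^{n-1}L^{-2}H^{-2}.
\end{equation}
The number of possible $y_0$ is $\ll(H^2P/S)^m\le(P/S)^mL^{4n}$.

Fix $y_0$. As it is a unit of $\cO$, two values of $y_1$ arising from the given
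subset differ by $qu$, where
$$
u\in\cO,\qquad\|y_0u\|\le P/S,\qquad\|u\|\ll HJ.
$$
Each column of $u$ lies in a rectangular box with half-sides $P/(Ss_i(y_0))$,
for $i<n$, and $O(HJ)$. The number of points of the fixed lattice $\cO$ in a
set is bounded by a constant times the volume of its unit neighborhood. Since
$s_i(y_0)\ll H^2P/S$, the number of $u$ is therefore
$$
\ll\Big(HJ\prod_{i<n}\frac{H^2P}{Ss_i(y_0)}\Big)^n
\ll\big(HJ\cdot H^{2n}L^2\big)^n\le(JL^7)^n,
$$
by \eqref{eqn:minors}. Multiplying the two counts proves the first assertion.

For the second, transpose. The transposes of $\cO$ and $\Ga$ are an order and
a congruence subgroup for the opposite algebra. The map
$z\mapsto{}^tz^{-1}$ preserves $\langle z\rangle$ and the measure, and carries
$\cF$ to a set of representatives for $G/{}^t\Ga$.
\end{proof}

\part{The circle method}

\section{Bilinear sums}
\label{sect:bilinear}

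\subsection{The rank}

The {\em Birch locus} of a system of forms of equal degree is the set of
complex points at which their differentials are linearly dependent. We will
use repeatedly that intersecting an affine cone with $c$ hypersurfaces through
the origin lowers its dimension by at most $c$.

\begin{lem}
\label{lem:rank}
Suppose that exactly $r\ge1$ of the $F_i$ have degree $k$.
\begin{enumerate}
\item If $k\ge2$ and their Birch locus has codimension at least $s$ in
$\Mat_n(\C)$, then $\codim Z_k\ge s^2/(4n^2)-r+1$.
\item If $k=1$ and every nontrivial complex linear combination of them is
$\tr(cx)$ with $c$ of rank at least $s$, then $\codim Z_1\ge2ns-r+1$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $Z_k$ is the union, over $\mathbb P^{r-1}$, of the corresponding sets
for single linear combinations. We may thus assume that $r=1$, and call the
form $F_1$. In case (2), $Z_1$ is defined by $cx=yc=0$.

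In case (1), let $\Lambda\subset\Mat_n(\C)$ be a subspace of codimension $c$.
The singular points of $F_1|_\Lambda$ at which $c$ further partial derivatives
vanish are singular for $F_1$. So the singular locus of $F_1|_\Lambda$ has
codimension at least $s-2c$ in $\Lambda$. Matrices $x$ of corank $j$ have
codimension $j^2$, and for them $\Lambda=x\Mat_n(\C)$ has codimension $jn$. If
$(x,y)\in Z_k$, then $xy$ is singular for $F_1|_\Lambda$. Hence
$$
\codim Z_k\ge\min_{0\le j\le n}\big(j^2+\max(0,s-2jn)\big).
$$
As a function of real $j$, the expression is smallest at $j=s/2n$.
\end{proof}

\begin{exam}
\label{exam:rank}
One nonsingular form of degree at least two has $\rho\ge n^2/4$. The trace has
$\rho=2n^2$. For $i\ge2$ the singular locus of $\tr x^i$ is $\{x^{i-1}=0\}$.
It consists of matrices of corank at least $n/(i-1)$, so it has codimension at
least $n^2/(i-1)^2$. Thus the system $(\tr x,\dots,\tr x^k)$ has
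$\rho\ge n^2/(4k^4)$.
\end{exam}

\begin{rem}
\label{rem:translate}
Replacing $f(x)$ by $f(xx_0)$, with $x_0$ invertible, does not change $\rho$.
\end{rem}

\subsection{Weyl's inequality}

We need Birch's form of Weyl's inequality, with arbitrary lower order terms.

\begin{lem}
\label{lem:birch}
Let $G_1,\dots,G_r$ be integral forms of degree $k\ge2$ in $\ell$ variables,
with Birch locus of codimension at least $\rho$. Let $\theta\in\R^r$ and
$1\le M\le U$. Then at least one of the following holds, with constants
depending only on the forms.
\begin{enumerate}
\item There is an integer $1\le q\ll M^{r(k-1)}$ with
$\|q\theta_i\|_\T\ll M^{r(k-1)}U^{-k}$ for all $i$.
\item For every real polynomial $\Phi$ with
$\deg(\Phi-\sum\theta_iG_i)<k$,
$$
\sum_{|u|_\infty\le U}e(\Phi(u))\ll U^\ell(\log2U)^\ell M^{-\rho/2^{k-1}}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
For $\mathbf u=(u_1,\dots,u_{k-1})\in\Z^{(k-1)\ell}$ put
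$\Psi_{ij}(\mathbf u)=\partial_{u_1}\cdots\partial_{u_{k-1}}\partial_jG_i$.
Let $\mathcal U$ be the set of $\mathbf u$ with $|\mathbf u|_\infty\le M$ and
$$
\Big\|\sum_i\theta_i\Psi_{ij}(\mathbf u)\Big\|_\T\le M^{k-1}U^{-k},
\qquad j=1,\dots,\ell.
$$
Differencing $k-1$ times and applying Davenport's shrinking lemma gives
$$
\Big|U^{-\ell}\sum_ue(\Phi(u))\Big|^{2^{k-1}}
\ll(\log2U)^\ell M^{-(k-1)\ell}\,\#\mathcal U;
$$
see \cite{Birch}, Lemmas 2.1--2.4. Terms of degree less than $k$ become
constant after differencing and play no role.

If $(\Psi_{ij}(\mathbf u))$ has rank $r$ for some $\mathbf u\in\mathcal U$, let
$q$ be the absolute value of a nonzero maximal minor. Cramer's rule gives (1).
Otherwise $\mathcal U$ lies in the cone where this matrix has smaller rank. The
cone meets the diagonal $u_1=\dots=u_{k-1}$ in the Birch locus, so it has
codimension at least $\rho$. Then $\#\mathcal U\ll M^{(k-1)\ell-\rho}$, which
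gives (2).
\end{proof}

\subsection{Sums over boxes}

Define the {\em height} of $\al\in(\R/\Z)^R$ at scale $T$ by
$$
Q_T(\al)=\min_{q\ge1}\ \max\big(q,\ T^{d_1}\|q\al_1\|_\T,\dots,
T^{d_R}\|q\al_R\|_\T\big).
$$
It is nondecreasing in $T$. For finitely supported functions $a,b$ on $\cO$ put
$$
B(a,b)=\sum_{x,y\in\cO}a(x)\,b(y)\,e(\al\cdot f(xy)).
$$
We treat the degrees one at a time, from the top, as in \cite{Schmidt} and
\cite{BHB}.

\begin{prop}
\label{prop:bilinear}
Let $\kappa=\rho/(4R(8d)^d)$ and $1\le Q\le\min(X,Q_{X^2}(\al))$. If $a$ and
$b$ are bounded by one and supported in $\{|x|_\infty\le X\}$, then
$$
B(a,b)\ll X^{2N+\eps}Q^{-\kappa}.
$$
\end{prop}

\begin{proof}
For $M\ge1$ and a large constant $C$, define
$$
W_d=1,\qquad W_{k-1}=C\,(M^RW_k)^{2k}\quad(k=d,\dots,1).
$$
Then $W_0\ll M^E$, where $E=2R(2d)^d$. Take $M=cQ^{1/E}$, with $c$ so small
that $W_0<Q$. We may assume that $M\ge1$, for otherwise $Q\ll1$. Consider the
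statement
\begin{itemize}
\item[$(*_k)$] there is a positive integer $q\le W_k$ with
$\|q\al_i\|_\T\le W_kX^{-2d_i}$ whenever $d_i>k$.
\end{itemize}
It is true for $k=d$, and false for $k=0$ since $W_0<Q_{X^2}(\al)$. Choose $k$
such that $(*_k)$ holds and $(*_{k-1})$ fails. Then $k$ occurs among the $d_i$.
Let $q$ be as in $(*_k)$ and put $U=X/W_k$. Note that $M\le U$ and $qU\le X$.

Cover the box by $\ll(X/U)^N$ disjoint sets
$\{x_0+qu\,:\,|u|_\infty\le U\}$, with $|x_0|_\infty\ll X$. Consider the part
$B_0$ of $B(a,b)$ coming from one pair of them, where $x=x_0+qu$ and
$y=y_0+qu'$. For $d_i>k$ write $\al_i=a_i/q+\beta_i$, with
$|\beta_i|\le W_kX^{-2d_i}/q$. The factor $e(a_if_i(xy)/q)$ is constant in
$B_0$. As a polynomial in $(u/U,u'/U)$, the function $\beta_if_i(xy)$ has
nonconstant coefficients
$$
\ll|\beta_i|X^{2d_i}\cdot qU/X\le1.
$$
By \eqref{eqn:separate} all these factors can be absorbed into $a$ and $b$, at
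the cost of a constant. The remaining phase is a polynomial $\Phi(u,u')$ of
degree at most $2k$, whose part of degree $2k$ is
$q^{2k}\sum_{d_i=k}\al_iF_i(uu')$. Two applications of Cauchy's inequality
remove the coefficients:
$$
|B_0|^4\ll U^{4N}\sum_{u_1,u_2,u_1',u_2'}
e\big(\Phi(u_1,u_1')-\Phi(u_2,u_1')-\Phi(u_1,u_2')+\Phi(u_2,u_2')\big),
$$
each variable ranging over the full box of radius $U$.

We apply Lemma~\ref{lem:birch}, with $\theta_i=q^{2k}\al_i$, to the forms
$$
F_i(u_1u_1')-F_i(u_2u_1')-F_i(u_1u_2')+F_i(u_2u_2'),\qquad d_i=k,
$$
of degree $2k$. Their Birch locus meets the subspace $u_2=u_2'=0$ inside
$Z_k$, so it has codimension at least $\rho$. If the first alternative held,
with an integer $q'$, then $q'q^{2k}$ would satisfy $(*_{k-1})$, by the choice
of $C$. So the second alternative holds, and
$$
B_0\ll U^{2N}X^\eps M^{-\rho/2^{2d+1}}\ll U^{2N}X^\eps Q^{-\kappa}.
$$
Now sum over the pairs of sets.
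\end{proof}

\section{Sums over the lattice}
\label{sect:sums}

From now on we assume \eqref{eqn:rank}. Put $A=2\Delta+2$, so that
$R+3\le A\le4dR$. Since $\rho\le2n^2$, the assumption implies
\begin{equation}
\label{eqn:numerics}
\kappa\ge140\,dRn\ge35An,\qquad n\ge2A.
\end{equation}
Fix $w\in C_c^\infty(\Mat_n(\R))$, let $T$ be large, and set
$$
\cE_T(\al)=\sum_{\ga\in\Ga}w(\ga/T)\,e(\al\cdot f(\ga)).
$$

\subsection{Minor arcs}

\begin{thm}
\label{thm:minor}
For all $\al$,
$$
\cE_T(\al)\ll T^{m+\eps}\min\big(Q_T(\al),T^{1/2}\big)^{-A}.
$$
\end{thm}

\begin{proof}
Put $Q=\min(Q_T(\al),T^{1/2})$, $L=Q^A$ and $H=L^{2/n}$. We have to show that
$\cE_T(\al)\ll T^{m+\eps}/L$.

\medskip
{\em Factorization.} Let $w$ be supported in $\|x\|\le C_w$, with $C_w\ge1$.
By \eqref{eqn:numerics}, $L^2\le T^{n/2}$. So
Proposition~\ref{prop:factor} applies with $z_0=1$, $S=T^{1/2}$ and $C_wT$ in
place of $P$, and gives
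$$
\cE_T(\al)=\frac1{c_S}\int_{\cF(H)}\ \sum_{x\in X_z,\ y\in Y_z}
w(xy/T)\,e(\al\cdot f(xy))\,dz+O(T^m/L).
$$
Now let $P$ be a sufficiently large constant multiple of $T^{1/2}$. In the
notation of Proposition~\ref{prop:flat}, $X_z\subset\Sigma_z'$ and
$Y_z\subset\Sigma_z$. These sets have $\ll P^m$ elements, and on them
\begin{equation}
\label{eqn:sizes}
\|x\|\le HP,\qquad\|y\|\le HP,\qquad\|xy\|\le P^2.
\end{equation}
The weight $w(xy/T)$ is a fixed smooth function of the bounded variables
$xz^{-1}/P$ and $zy/P$. By \eqref{eqn:separate}, it suffices to prove that
\begin{equation}
\label{eqn:goal}
\int_{\cF(H)}\sup_{a,b}|B(a,b)|\,dz\ll T^{m+\eps}/L,
\end{equation}
where $a$ and $b$ are bounded by one and supported in $\Sigma'_z$ and
$\Sigma_z$, respectively.

\medskip
{\em Averaging.} We claim that, at a cost of $O(T^m/L)$ in \eqref{eqn:goal},
one may replace $a,b$ by functions $\tilde a,\tilde b$ on $\cO$ which are
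supported in $\|x\|\le2HP$ and satisfy
\begin{equation}
\label{eqn:sup}
|\tilde a|,\ |\tilde b|\ll(L^{15}/P)^n.
\end{equation}
If $L^{15}\ge P$, no change is needed. Otherwise $Q<T^{1/2}$, so there is a
$q\le Q$ with $\|q\al_i\|_\T\le QT^{-d_i}$ for all $i$. Put $J=QHL$. Since
$Q^3\le L$ and $H^2\le L$,
\begin{equation}
\label{eqn:L15}
qJ^2L^{11}\le L^{15}<P.
\end{equation}
In particular Proposition~\ref{prop:flat} applies. Set $a$ and $b$ equal to
zero on the exceptional sets $E'_z$ and $E_z$ which it provides. This changes
$B(a,b)$ by $\ll P^m(\#E_z+\#E_z')$, whose integral is $\ll T^m/L$.

Partition $\cO$ into cells $x_0+q\{0,\dots,U-1\}^N$, where
$U=\lceil cP/(qJ)\rceil$ and $c$ is so small that the cells have diameter at
most $P/J$. Let $\tilde a,\tilde b$ be the averages of $a,b$ over cells.
Proposition~\ref{prop:flat} bounds them by
$$
\ll U^{-N}(P/qJ)^m(JL^{11})^n\ll(qJ^2L^{11}/P)^n,
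$$
and \eqref{eqn:sup} follows from \eqref{eqn:L15}.

Suppose that $x\in\Sigma_z'$ and $y\in\Sigma_z$, and let $\tilde x,\tilde y$
lie in the cells of $x,y$. Then $\tilde x\tilde y\equiv xy\bmod q\cO$ and, by
\eqref{eqn:sizes},
$$
\|\tilde x\tilde y-xy\|\ll HP^2/J\ll T/(QL).
$$
So $f_i(\tilde x\tilde y)-f_i(xy)$ is a multiple of $q$ of size
$\ll T^{d_i}/(QL)$. Its product with $\al_i$ is within $O(1/L)$ of an integer.
Consequently
$$
B(\tilde a,\tilde b)-B(a,b)\ll\#\Sigma_z'\cdot\#\Sigma_z/L\ll T^m/L,
$$
which proves the claim.

\medskip
{\em The bilinear estimate.} Apply Proposition~\ref{prop:bilinear} with $X$ a
large constant multiple of $HP$. This is allowed, because $X^2\ge T$. As
$X^{2N}\ll L^{4n}T^N$, we get from \eqref{eqn:sup} and \eqref{eqn:numerics}
$$
B(\tilde a,\tilde b)\ll\frac{L^{30n}}{T^n}\cdot L^{4n}T^{N+\eps}Q^{-\kappa}
\le T^{m+\eps}L^{-n}.
$$
Since $\cF$ has finite volume, \eqref{eqn:goal} follows.
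\end{proof}

\subsection{Major arcs}

Consider triples $(q,a,\beta)$, where $q\ge1$, $a\in(\Z/q\Z)^R$ has order $q$,
and $\beta\in\R^R$. The {\em size} of a triple is
$Y=q\max(1,|\beta|_\infty)$, and the triple {\em represents} the point $\al$
with
$$
\al_i=a_i/q+\beta_iT^{-d_i}.
$$
By definition, $Q_T(\al)$ is the least size of a triple representing $\al$.

If $T>2Y_0^2$, distinct triples of size at most $Y_0$ represent distinct
points. Indeed, distinct fractions with denominators $q,q'$ differ by at least
$1/qq'$, whereas $qq'|\beta-\beta'|_\infty/T\le2Y_0^2/T$. In particular,
$Q_T(\al)=Y$ when $T>2Y^2$. Finally, for all $Y_0\ge1$,
\begin{equation}
\label{eqn:measure}
\sum_{q,a}\int_{Y\le Y_0}d\beta\ll Y_0^{R+1},\qquad
\vol\{\al\,|\,Q_T(\al)\le Y_0\}\ll Y_0^{R+1}T^{-\Delta}.
\end{equation}

Define
$$
C_q(a)=\int_{K_f}e(a\cdot f(g)/q)\,dg,\qquad
I(\beta)=\int w(x)\,e(\beta\cdot F(x))\,d\mu(x),
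$$
where $f(g)$ is read modulo $q$ and $K_f$ has volume one.

\begin{lem}
\label{lem:major}
If $\al$ is represented by a triple $(q,a,\beta)$ of size $Y$, then
\begin{equation}
\label{eqn:major}
\cE_T(\al)=v^{-1}T^m\big(C_q(a)I(\beta)+O(Y^NT^{-\delta_0})\big).
\end{equation}
Moreover, every triple satisfies
\begin{equation}
\label{eqn:decay}
C_q(a)I(\beta)\ll Y^{-R-2}.
\end{equation}
\end{lem}

\begin{proof}
The function $e(a\cdot f(\ga)/q)$ is constant on the at most $q^N$ cosets of
$\Ga_q$, and its average is $C_q(a)$, by strong approximation. On each coset
apply Proposition~\ref{prop:equi} to
$$
\phi(x)=w(x)\,e\Big(\sum_i\beta_iT^{-d_i}f_i(Tx)\Big).
$$
We have $\|\phi\|_{C^1}\ll1+|\beta|_\infty$ and
$\mu(\phi)=I(\beta)+O(|\beta|_\infty/T)$. This gives \eqref{eqn:major}.

For large $T>2Y^2$, comparison with Theorem~\ref{thm:minor} yields
$$
C_q(a)I(\beta)\ll T^\eps Y^{-A}+Y^NT^{-\delta_0}.
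$$
The left side does not involve $T$. Take $T=(2Y)^B$, with $B$ large and fixed,
and $\eps=1/B$. Since $A\ge R+3$, we obtain \eqref{eqn:decay}.
\end{proof}

\subsection{Local densities}
\label{sect:densities}

Apply \eqref{eqn:decay} first with $q=1$, and then with $\beta=0$ and a weight
for which $I(0)\ne0$. This gives
$$
I(\beta)\ll(1+|\beta|_\infty)^{-R-2},\qquad C_q(a)\ll q^{-R-2}.
$$
Hence
$$
\fJ_w(\tau)=\int_{\R^R}I(\beta)\,e(-\beta\cdot\tau)\,d\beta,\qquad
\fS(t)=\sum_{q,a}C_q(a)\,e(-a\cdot t/q)
$$
converge absolutely and uniformly. By Fourier inversion, $\fJ_w$ is a
continuous density for the compactly supported measure $F_*(w\mu)$. By
orthogonality, the terms of $\fS(t)$ with $q$ dividing a given $q_0$ add up to
\begin{equation}
\label{eqn:partial}
\fS_{q_0}(t)=q_0^R\,\vol\{g\in K_f\,|\,f(g)\equiv t\bmod q_0\}.
\end{equation}
This is multiplicative in $q_0$. It follows that $\fS(t)=\prod_p\sigma_p(t)$,
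with $\sigma_p(t)=1+O(p^{-2})$.

\section{The asymptotic formula}
\label{sect:final}

\subsection{Smooth weights}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sum to be evaluated is
$$
\int_{(\R/\Z)^R}\cE_T(\al)\,e(-\al\cdot t)\,d\al.
$$
Put $Y_0=T^\eta$, with $\eta=\delta_0/(N+R+2)$, and split the integral
according to the height of $\al$.
\begin{itemize}
\item The range $Q_T(\al)>T^{1/2}$ contributes
$\ll T^{m+\eps-A/2}=T^{m-\Delta-1+\eps}$, by Theorem~\ref{thm:minor}.
\item The range $Y_0<Q_T(\al)\le T^{1/2}$ contributes
$\ll T^{m-\Delta+\eps}/Y_0$, by Theorem~\ref{thm:minor},
\eqref{eqn:measure} and a dyadic decomposition.
\item The range $Q_T(\al)\le Y_0$ is parametrized bijectively by the triples
of size at most $Y_0$, with $d\al=T^{-\Delta}d\beta$. The error term in
\eqref{eqn:major} contributes
$\ll T^{m-\Delta-\delta_0}Y_0^{N+R+1}=T^{m-\Delta}/Y_0$.
\end{itemize}
What is left is
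$$
\frac{T^{m-\Delta}}v\sum_{q,a}\int_{Y\le Y_0}C_q(a)\,e(-a\cdot t/q)\,
I(\beta)\,e\Big(-\sum_i\beta_it_iT^{-d_i}\Big)\,d\beta.
$$
By \eqref{eqn:measure} and \eqref{eqn:decay}, removing the restriction on $Y$
costs $\ll T^{m-\Delta}/Y_0$. All estimates are independent of $t$. In view of
Section~\ref{sect:densities}, the theorem holds with $\delta=\eta/2$.
\end{proof}

\subsection{Norm balls}

A point of $\sG$ with $f(g)=t$ is {\em nonsingular} if the differentials of
the $f_i$ are independent on the tangent space of $\sG$ at $g$. A
{\em nonsingular real point at infinity} is a common zero in $\Mat_n(\R)$ of
$\det,F_1,\dots,F_R$ at which their differentials are independent.

\begin{coro}
\label{coro:ball}
Assume \eqref{eqn:rank}. Fix $t\in\Z^R$ and a norm on $\Mat_n(\R)$. The number
of $\ga\in\Ga$ of norm at most $T$ with $f(\ga)=t$ is
$$
(c+o(1))\,T^{n^2-n-\Delta}
$$
for some $c\ge0$. If $f=t$ has a nonsingular point in every $K_p$ and a
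nonsingular real point at infinity, then $c>0$.
\end{coro}

\begin{proof}
The functional $w\mapsto\fJ_w(0)$ is positive, so it is a Radon measure
$\mu_F$. It is homogeneous of degree $m-\Delta$, and hence gives no mass to
the boundary of the unit ball $\mathcal B$. Approximate the characteristic
function of $\mathcal B$ from above and below. Theorem~\ref{thm:main} and the
continuity of $\fJ_w$ give the formula, with
$c=v^{-1}\fS(t)\mu_F(\mathcal B)$.

A nonsingular point in $K_p$ gives $\sigma_p(t)>0$, by the implicit function
theorem. A nonsingular real point at infinity can be scaled into the interior
of $\mathcal B$. Near it, $\mu$ is a smooth positive density on $\{\det=0\}$,
and $F$ is a submersion on this hypersurface. Thus $\mu_F(\mathcal B)>0$.
\end{proof}

\begin{coro}
\label{coro:sa}
Assume \eqref{eqn:rank}, and let $V\subset\sG$ be defined by $f=t$. If there
is a nonsingular real point at infinity, then every finite adelic point of $V$
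with nonsingular components lies in the closure of $V(\Q)$.
\end{coro}

\begin{proof}
Let $g$ be such a point. As $K_f$ shrinks, the sets $K_fg$ form a basis of
neighborhoods of $g$. Given $K_f$, choose $\ga_0\in\sG(\Q)\cap K_fg$, by strong
approximation. Clear the denominators of the polynomials $f_i(x\ga_0)-t_i$. By
Remark~\ref{rem:translate} and Corollary~\ref{coro:ball}, they have a common
zero $\ga\in\sG(\Q)\cap K_f$. Then $\ga\ga_0\in V(\Q)\cap K_fg$.
\end{proof}

\subsection{Characteristic polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
By Newton's identities, prescribing $a_1,\dots,a_k$ amounts to prescribing
integers $t_i=\tr x^i$, for $i\le k$. The integral matrices of determinant $b$
form finitely many cosets $\SL_n(\Z)x_j$. On each of them apply
Corollary~\ref{coro:ball} to $f_i(\ga)=\tr((\ga x_j)^i)$, measuring $\ga$ by
the norm of $\ga x_j$. Here $R=d=k$, and \eqref{eqn:rank} holds by
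Example~\ref{exam:rank} and Remark~\ref{rem:translate}.

It remains to find a coset with a positive constant. The coefficients of the
characteristic polynomial are coordinates on the affine space of companion
matrices. So $\det x,\tr x,\dots,\tr x^k$ have independent differentials at
every companion matrix, in characteristic zero. We may take $x_1$ to be an
integral companion matrix with the prescribed coefficients and determinant.
For this coset, $\ga=1$ is a nonsingular point in every $K_p$. If $x_0$ is the
companion matrix of $X^n$, then $x_0x_1^{-1}$ is a nonsingular real point at
infinity.
\end{proof}

\subsection{Prime values}

Let $\vartheta(t)=\log t$ if $t$ is a positive prime, and $\vartheta(t)=0$
otherwise. Put
$$
\lambda_p=(1-1/p)^{-R}\,\vol\{g\in K_p\,|\,f_1(g)\cdots f_R(g)\in\Z_p^\times\}.
$$

\begin{thm}
\label{thm:pnt}
Assume \eqref{eqn:rank}. Then $\lambda_p=1+O(p^{-2})$, and for every
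$w\in C_c^\infty(\Mat_n(\R))$
$$
\lim_{T\to\infty}\frac1{T^m}\sum_{\ga\in\Ga}w(\ga/T)\prod_i\vartheta(f_i(\ga))
=\frac1v\prod_p\lambda_p\int_{F_1,\dots,F_R>0}w\,d\mu.
$$
\end{thm}

\begin{proof}
By \eqref{eqn:partial}, the average of $\fS_{q_0}(t)$ over
$t\in((\Z/q_0\Z)^\times)^R$ is $\prod_{p|q_0}\lambda_p$. Since
$\fS_p(t)=1+O(p^{-2})$, the first claim follows.

Multiply the formula of Theorem~\ref{thm:main} by $\prod\vartheta(t_i)$ and sum
over $|t_i|\ll T^{d_i}$; no other $t$ contribute. The weights add up to
$O(T^\Delta)$, so the total error is $O(T^{m-\delta})$. For the same reason,
replacing $\fS$ by $\fS_{q_0}$ changes the normalized sum by
$O(\sup_t|\fS(t)-\fS_{q_0}(t)|)$. For fixed $q_0$, the prime number theorem in
arithmetic progressions gives the limit
$$
\frac1v\prod_{p|q_0}\lambda_p\int_{\R_{>0}^R}\fJ_w(\tau)\,d\tau.
$$
Take $q_0=j!$ and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
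The first hypothesis says that all $\lambda_p$ are positive. By the second,
the real matrices of rank $n-1$ at which all $F_i$ are positive form a nonempty
manifold $\mathcal M$ of dimension $N-1$. Let $W\subset\sG$ be the Zariski
closure of the set of $\ga$ with all $f_i(\ga)$ prime. By
Theorem~\ref{thm:pnt}, each point of $\mathcal M$ is a limit of points
$\ga_j/T_j$, with $\ga_j\in W$ and $T_j\to\infty$. So $\mathcal M$ lies in the
cone over the part at infinity of the projective closure of $W$. That cone has
dimension at most $\dim W$. Hence $\dim W=N-1$ and $W=\sG$.
\end{proof}

\end{document}
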